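\documentclass[a4paper,11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\numberwithin{equation}{section}

\title{Replica symmetry of the Euclidean assignment problem\\ at every positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Place $n$ red and $n$ blue points independently and uniformly in a cube of volume $n$ in $\R^d$. A perfect matching $\sigma$ between the two colours is given the weight
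\[
\exp\Big\{-\beta\sum_i|y_i-x_{\sigma(i)}|^p\Big\},
\]
where $y_i$ and $x_j$ are the red and blue points. This is the random Euclidean assignment problem at inverse temperature $\beta$. Replica symmetry is the assertion that the fraction of edges shared by two independent samples does not fluctuate as $n\to\infty$.

\noindent We prove replica symmetry for all $d\ge3$, $p\ge1$ and $\beta>0$. More generally, every sum of bounded functions of the edges concentrates under the Gibbs measure.

\noindent For $p<d$, which includes the linear and quadratic costs, we also show that the free energy converges, that the overlap has a deterministic limit which is continuous in $\beta$, and that the edge marginals can be approximated by computations in boxes of bounded size.
\end{abstract}

\section{Introduction}

The assignment problem asks for a perfect matching of least cost between two sets of $n$ objects. When the costs are random, weighting each matching by $e^{-\beta\,\mathrm{cost}}$ produces a disordered system. A basic question about such a system is whether its Gibbs measure splits into several macroscopically different states. If it does not, the system is called replica symmetric.

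In the mean-field model the costs are independent. M\'ezard and Parisi \cite{MP85} analysed that model under the hypothesis of replica symmetry, and their predictions at zero temperature were confirmed by Aldous \cite{Ald} and W\"astlund \cite{Was}. Talagrand \cite{Tal} treated an unbalanced version at high temperature. Recently Shkrob \cite{Shk} established the replica symmetric formula for the free energy at all temperatures. Among the directions left open at the end of \cite{Shk} are the concentration of the overlap around a deterministic limit, and the study of the same Gibbs measures for points in a space of fixed dimension.

In the Euclidean model the costs are powers of distances between random points. The graph of short edges is then far from a tree, and there is no closed cavity recursion. Replica symmetry is an assumption in the expansions of Euclidean matching problems around mean field theory \cite{MP88,LPS}. The rigorous theory has concentrated on the minimal cost. Its order was found in the plane by Ajtai, Koml\'os and Tusn\'ady \cite{AKT}, and the constant for $p=2$ by Ambrosio, Stra and Trevisan \cite{AST}, following \cite{CLPS}. For $d\ge3$ the cost per point converges. This was shown for $p<d/2$ in \cite{BM,BB}, among other works, and for all $p\ge1$ by Goldman and Trevisan \cite{GT}.

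At positive temperature, the closest results concern related models, either on the line or in a perturbative regime. Biskup and Richthammer \cite{BR} classify the Gibbs measures on permutations of a subset of $\R$. Fan, Wee and Yang \cite{FWY} prove that the marginals of a planted matching on the line are locally computable. For permutations of a single Poisson process at low density, Armend\'ariz, Ferrari and Frevenza \cite{AFF} obtain uniqueness among finite cycle Gibbs measures by exchanging two samples inside a finite set that no cycle crosses.

Here we take two independent clouds in dimension $d\ge3$ and impose no restriction on the temperature. We superpose two matchings and exchange them along parts of the resulting cycles. This device goes back to Heilmann and Lieb \cite{HL}, and is used to prove uniqueness in \cite{vdB,She,AFF}. It gives a conclusion at once when all cycles are short. In our model they are not: by Lemmas \ref{doubling} and \ref{ward}, two distant points lie on a common cycle with probability bounded below on average, at every temperature. We therefore have to control the long cycles, and we do so in three steps.

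First, the two matchings can hardly be told apart along a long strand that passes near another one. Otherwise, reconnecting the two strands would create a visible kink, and kinks are rare. This is a quantitative relative of the chain swapping of Chandgotia, Sheffield and Wolfram \cite{CSW}. It gives no information if there is only one long strand. Second, we show that the free energy is linear, up to a bounded error, in the number of red points carried from one place to another, however distant. The proof integrates by parts in the disorder, in the spirit of \cite{AW,Cha}, against the Coulomb field that appears in \cite{CLPS}. Third, we carry four red points to a distant place in one of the two systems only. This forces several strands to appear, and by the second step they do not close up nearby. The first step then applies.

Section \ref{s-results} states the results, and \S\ref{s-super} contains the estimates on superpositions. The free energy is treated in \S\ref{s-free}, replica symmetry in \S\ref{s-rs}, and the limit of the overlap in \S\ref{s-limit}. A transport estimate is deferred to the appendix.

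\section{Setting and results}\label{s-results}

Fix $d\ge3$ and $p\ge1$. Let $\ell=n^{1/d}$ and $\Lambda=[0,\ell]^d$. The \emph{blue} points $x_1,\dots,x_n$ and the \emph{red} points $y_1,\dots,y_n$ are independent and uniform in $\Lambda$. A \emph{matching} is a permutation $\sigma$ of $\{1,\dots,n\}$, which joins red $i$ to blue $\sigma(i)$. Put
\[
D_i=|y_i-x_{\sigma(i)}|,\qquad H(\sigma)=\sum_iD_i^p,\qquad
\mu(\sigma)=\frac{e^{-\beta H(\sigma)}}{Z},\qquad f_n(\beta)=\frac1n\E\log Z,
\]
where $Z$ normalises $\mu$. We write $\nu(\varphi)$ for the mean of $\varphi$ under a measure $\nu$ on matchings. The \emph{overlap} of two matchings is
\[
Q(\sigma,\tau)=\frac1n\#\{i:\sigma(i)=\tau(i)\}.
\]
For an array $g\in[-1,1]^{n\times n}$ let $g(\sigma)=\sum_ig(i,\sigma(i))$. Given two probability measures on matchings, define
\[
\cD(\nu,\nu')=\frac1n\max_g\sum_{\sigma,\tau}\nu(\sigma)\nu'(\tau)\,|g(\sigma)-g(\tau)|.
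\]
The maximiser may depend on the points in an arbitrary way. Throughout, $I$ is a compact subinterval of $(0,\infty)$ and $\beta\in I$. Constants $C,c$ depend only on $d$, $p$ and $I$ unless we indicate otherwise.

\paragraph{Replica symmetry.}

\begin{teo}\label{T1}
Let $d\ge3$ and $p\ge1$. Then
\[
\lim_{n\to\infty}\,\sup_{\beta\in I}\,\E\,\cD(\mu,\mu)=0.
\]
In particular, $\E\operatorname{Var}_{\mu\otimes\mu}(Q)\to0$ for every $\beta>0$.
\end{teo}

\paragraph{The thermodynamic limit.}
We compare $\mu$ with a measure built from small systems. Let $\delta\in(0,1)$ and $m\in\mathbb N$. Partition $\Lambda$ into cubes of side
\[
L=\ell\big/\big\lceil\ell/((1+\delta)m)^{1/d}\big\rceil,
\]
so that $L^d\le(1+\delta)m$ and $L^d\to(1+\delta)m$ as $n\to\infty$. A cube is \emph{active} if it contains at least $m$ points of each colour. In each active cube, \emph{retain} the $m$ points of each colour with the smallest labels. All other points are \emph{spare}. Let $\sigma_0$ be a matching of least cost between the spare reds and the spare blues.

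Let $\Sigma$ be the set of matchings that extend $\sigma_0$ and match the retained points of each cube among themselves. The \emph{glued measure} is
\[
\mu^{\delta,m}=\mu(\,\cdot\mid\Sigma).
\]
Under it the active cubes are independent, and each carries the Gibbs measure of its own $2m$ retained points.

\begin{teo}\label{T2}
Let $d\ge3$ and $1\le p<d$. There are continuous functions $f$ and $q$ on $(0,\infty)$ such that, for every $\beta>0$, as $n\to\infty$,
\[
\E\Big|\frac1n\log Z-f(\beta)\Big|\to0,\qquad
\E\big[\mu\otimes\mu\big(|Q-q(\beta)|\big)\big]\to0.
\]
Moreover,
\begin{equation}\label{local}
\lim_{\delta\to0}\,\limsup_{m\to\infty}\,\limsup_{n\to\infty}\,\sup_{\beta\in I}\,\E\,\cD(\mu,\mu^{\delta,m})=0.
\end{equation}
\end{teo}

Choosing $g$ to be the sign of the difference of the marginals gives
\[
\frac1n\sum_{i,j}\big|\mu(\sigma(i)=j)-\mu^{\delta,m}(\sigma(i)=j)\big|\le\cD(\mu,\mu^{\delta,m}).
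\]
Thus \eqref{local} says that, to any prescribed average accuracy, the marginals can be computed in boxes whose size does not depend on $n$. The proofs give no rate of convergence and no formula for $f$ or $q$, and they do not cover $d\le2$.

\section{Superposition of two matchings}\label{s-super}

Let $W_p$ be the Wasserstein distance between measures of equal mass. For independent uniform points $U_i,U_i'$ in $[0,1]^d$, with $d\ge3$, \cite[Theorem 1.1]{GT} gives
\begin{equation}\label{akt}
\E\,W_p^p\Big(\sum_{i\le k}\delta_{U_i},\sum_{i\le k}\delta_{U_i'}\Big)\le Ck^{1-p/d},\qquad k\ge1.
\end{equation}
By Jensen's inequality, the same bound holds with $k$ times Lebesgue measure as the second argument.

\begin{lema}\label{energy}
For all $n$ we have $|f_n(\beta)|\le C$ and $-f_n'(\beta)=\E\mu(H)/n\le C$.
\end{lema}

\begin{proof}
By \eqref{akt}, $\E\log Z\ge-\beta\,\E\min H\ge-Cn$. From $Z\le\prod_i\sum_je^{-\beta|y_i-x_j|^p}$ and Jensen's inequality we get $f_n(\beta)\le\log\int_{\R^d}e^{-\beta|x|^p}dx$. Since $f_n$ is convex, these bounds on an interval larger than $I$ control $f_n'$ on $I$.
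\end{proof}

If red $i$ is moved a distance at most $t$, Jensen's inequality shows that the new partition function $Z'$ satisfies
\begin{equation}\label{jensen}
\log Z'\ge\log Z-\beta pt\,\mu\big((D_i+t)^{p-1}\big).
\end{equation}

The \emph{superposition} $F$ of $\sigma$ and $\tau$ is the multigraph formed by the edges of both, without a record of which matching each edge came from. It is a disjoint union of cycles. The \emph{size} of a cycle is its number of reds, so a double edge has size one. A \emph{step} leads from a red to the next red on its cycle, and $\kappa=\tau^{-1}\sigma$ advances every red by one step. Under $\mu\otimes\mu$ the law of $F$ is
\begin{equation}\label{pi}
\pi(F)=2^{c(F)}w(F)/Z^2,
\end{equation}
where $c(F)$ is the number of cycles of size at least two, and $w(F)$ is the product of $e^{-\beta|e|^p}$ over the edges $e$ of $F$.

\paragraph{The cost of moving a point.}
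For reds $i\ne j$, let $Z(a,b)$ be the partition function with $i$ placed at $a$ and $j$ placed at $b$. Set
\[
G_{ij}=\log\frac{Z(y_i,y_j)^2}{Z(y_i,y_i)\,Z(y_j,y_j)}.
\]
The next identity is a variant of the relation between monomer correlations and double dimer loops; see for instance \cite{Tag}.

\begin{lema}\label{doubling}
For any positions of the points, $\pi(i\text{ and }j\text{ lie on the same cycle})=\frac12e^{-G_{ij}}$. In particular $G_{ij}\ge-\log2$.
\end{lema}

\begin{proof}
Take a matching counted by $Z(y_i,y_i)$ and colour it black. Take one counted by $Z(y_j,y_j)$ and colour it white. Attach the two black edges ending at $y_i$ to red $i$, and the two white edges ending at $y_j$ to red $j$. This gives a superposition $F$ of the same weight, whose colours alternate at every vertex except $i$ and $j$.

Cycles have an even number of edges, so such a colouring exists exactly when $i$ and $j$ are on the same cycle. That cycle then has one admissible colouring, and every other cycle of size at least two has two. There are four ways to distribute the labels $i,j$ among the two black and the two white edges. Hence $Z(y_i,y_i)Z(y_j,y_j)$ is the sum of $4\cdot2^{c(F)-1}w(F)$ over these $F$. Compare with \eqref{pi}.
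\end{proof}

\begin{lema}\label{ward}
For $1\le t\le\ell/4$,
\[
\E\sum_{i\ne j}\one\{|y_i-y_j|\le t\}\,(G_{ij}+\log2)\le Cnt^d.
\]
\end{lema}

\begin{proof}
Let $\mathbb T$ be the torus of side $2\ell$ and volume $V=2^dn$. Reflections fold $\mathbb T$ onto $\Lambda$ by a $1$-Lipschitz map. Realise the $y_i$ as the images of independent uniform points $\hat y_i\in\mathbb T$.

Let $\chi$ be a smooth probability density, supported in the unit ball and bounded below on the ball of radius $1/2$. For $1\le t\le\ell/2$ put $\chi_t=t^{-d}\chi(\cdot/t)$, and let $\E_t$ be the expectation with density $V\chi_t(\hat y_1-\hat y_2)$.

Solve $-\Delta u=\chi_t-1/V$ on $\mathbb T$. The gradient of the Green function of $\mathbb T$ is at most $C|x|^{1-d}$, so $|\nabla u(x)|\le C(1+|x|)^{1-d}$ uniformly in $t$. Integrate by parts in $\hat y_1$, and then use the symmetry of $Z$ in the reds $2,\dots,n$:
\[
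\E_t\log Z-\E\log Z
=V\,\E\big[\nabla_1\log Z\cdot\nabla u(\hat y_1-\hat y_2)\big]
=\frac V{n-1}\,\E\big[\nabla_1\log Z\cdot\mathcal E\big],
\]
where $\mathcal E=\sum_{j\ge2}\nabla u(\hat y_1-\hat y_j)$. Given $\hat y_1$, this is a sum of independent centred vectors. Because $d\ge3$, the integral $\int_{\mathbb T}|\nabla u|^r$ is bounded for each $r\ge2$. Rosenthal's inequality then bounds every moment of $\mathcal E$. Also $|\nabla_1\log Z|\le\beta p\,\mu(D_1^{p-1})$, and this is bounded in $L^{p/(p-1)}$ by Lemma \ref{energy}. H\"older's inequality yields
\begin{equation}\label{w1}
|\E_t\log Z-\E\log Z|\le C.
\end{equation}

Now take $t=1$ and move red $2$ onto $y_1$. By \eqref{jensen} and symmetry,
\begin{equation}\label{w2}
\E_1\log Z-\E_1\log Z(y_1,y_1)
\le\frac{\beta pV}{n-1}\,\E\Big[\mu\big((D_2+1)^{p-1}\big)\sum_{j\ne2}\chi_1(\hat y_j-\hat y_2)\Big]\le C,
\end{equation}
again by H\"older's inequality, since the sum has bounded moments.

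The laws of $Z(y_1,y_1)$ and $Z(y_2,y_2)$ under $\E_t$ coincide and do not depend on $t$. So \eqref{w1} and \eqref{w2} give $\E_tG_{12}\le C$. As $G_{12}+\log2\ge0$, we may restrict to the event $\{\hat y_1=y_1,\hat y_2=y_2\}$, which has probability $4^{-d}$ and is independent of the points. Using $\chi_{2t}$ we obtain $\E[\one\{|y_1-y_2|\le t\}(G_{12}+\log2)]\le Ct^d/n$. Sum over pairs.
\end{proof}

\paragraph{Reconnecting two strands.}
Fix $g\in[-1,1]^{n\times n}$, a superposition $F$ and an integer $T\ge1$. Leave a red $i$ along one of its two edges, and let $i_1,i_2,\dots$ be the reds met in turn. The \emph{drift} of this arm is
\[
\frac1T\sum_{t=1}^T\big[g(\text{edge leaving }i_t)-g(\text{edge entering }i_t)\big]\in[-2,2].
\]
Let $\alpha_T(i)$ be the larger of the absolute values of the two drifts at $i$. Let $b_T(i)$ be the sum of the two drifts.

Two reds are \emph{$s$-separated} if both lie on cycles of size greater than $s$, and neither is within $s$ steps of the other. A red $i$ is \emph{$(R,K,s)$-good} if it has a \emph{partner} $j$ with the following properties:
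\begin{itemize}
\item $i$ and $j$ are $s$-separated, and $|y_i-y_j|\le R$;
\item the four edges of $F$ at $i$ and $j$ have length at most $K$;
\item each of the balls $B(y_i,R)$ and $B(y_j,R)$ contains at most $K$ reds.
\end{itemize}

\begin{lema}\label{switch}
Given $\eps\in(0,1)$ and $R,K\ge1$, there are $s\in\mathbb N$ and $c>0$ with the following property. For all large $n$, all positions of the points and all $g$, with $\pi$-probability at least $1-e^{-cn}$ there is $T\le s$ such that
\[
\sum_{i\ (R,K,s)\text{-good}}\alpha_T(i)\le3\eps n.
\]
\end{lema}

\begin{proof}
Put $C_1=2\exp\{2(\max I)(K+R)^p\}$ and $\theta=\eps/(64KC_1)$. Say that a red is a \emph{kink} if $|b_T(i)|>\eps/2$.

We first show that kinks are rare for some $T$. Orient a cycle, and let $h\in[-2,2]$ be the value of $g$ on the outgoing edge of a red minus its value on the incoming edge. Numbering the reds along the cycle,
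\[
b_T(i)=\frac1T\sum_{t=1}^T\big(h(i+t)-h(i-t)\big).
\]
At frequency $\omega\in[-\pi,\pi]$, the multiplier of this convolution has modulus at most $C\min\{T|\omega|,(T|\omega|)^{-1}\}$. Parseval's identity gives the usual square function bound (compare \cite{JKRW}),
\[
\sum_{T=1,2,4,\dots}\ \sum_ib_T(i)^2\le Cn.
\]
Hence there is $J=J(\eps,\theta)$ such that every $F$ has at most $\theta n$ kinks for some $T\in\{1,2,\dots,2^{J-1}\}$ that is a power of two. Take $s=2^J$.

Fix such a $T$. Let $\mathcal F$ be the set of superpositions with at most $\theta n$ kinks and with more than $\eps n$ good reds satisfying $\alpha_T(i)>\eps$. It suffices to show that $\pi(\mathcal F)$ is exponentially small.

Let $F\in\mathcal F$, and choose a partner for each of these reds. At most $K\theta n\le\eps n/2$ of them have a kink as partner. Let $i$ be one of the others, and let $j$ be its partner. Denote the drifts at $i$ by $a_1,a_2$, with $|a_1|>\eps$, and those at $j$ by $a_3,a_4$. Exchange the blue endpoint of the second edge at $i$ with that of one of the edges at $j$. Because $i$ and $j$ are $s$-separated, the new value of $b_T(i)$ is $a_1+a_3$ or $a_1+a_4$, according to the choice. Since
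\[
(a_1+a_3)+(a_1+a_4)=2a_1+b_T(j),
\]
one of the two choices makes $i$ a kink. Call that choice the \emph{move} at $i$. It changes $c(F)$ by at most one and creates two edges of length at most $K+R$. So it decreases $\pi$ by a factor of at most $C_1$.

There are at least $\eps n/2$ moves. Two moves conflict if a red of one is within $s$ steps of a red of the other. Each move conflicts with at most $M=2(2s+1)(K+1)$ moves. Let $k=\lfloor\theta n/M\rfloor$. There are then at least $(\eps n/4)^k/k!$ sets of $k$ moves without conflicts.

Perform such a set of moves, and call the result $F'$. Then $\pi(F')\ge C_1^{-k}\pi(F)$, and each of the $k$ reds $i$ is a kink of $F'$. The value of $b_T$ has changed at no more than $2k(2T+1)\le\theta n$ reds, so $F'$ has at most $2\theta n$ kinks. To recover $F$ and the moves from $F'$, it is enough to specify $k$ kinks and, for each of them, a partner and the two exchanged edges. There are at most $(2\theta n)^k(4K)^k/k!$ possibilities. Therefore
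\[
\pi(\mathcal F)\le\Big(\frac{8K\theta C_1}{\eps/4}\Big)^k=2^{-k}.\qedhere
\]
\end{proof}

\section{Existence of the free energy}\label{s-free}

In this section $p<d$. The argument is a positive temperature version of the subadditivity used in \cite{BM,BB,GT}. Let $\lambda n$ be the number of spare reds. The following estimate is proved in the appendix.

\begin{lema}\label{spare}
For $m\ge m_0(\delta)$ and $n\ge n_0(\delta,m)$, a given cube is inactive with probability at most $\delta$, and
\[
\E\lambda\le2\delta,\qquad\E H(\sigma_0)\le Cn\delta^{1-p/d}.
\]
\end{lema}

\begin{lema}\label{free}
There is a continuous function $f$ such that $n^{-1}\log Z\to f(\beta)$ in $L^1$. For $m\ge m_1(\delta)$, $n\ge n_1(\delta,m)$ and all $\beta\in I$,
\begin{equation}\label{near}
\E\log\frac1{\mu(\Sigma)}\le Cn\delta^{1-p/d},\qquad\E\mu^{\delta,m}(H)\le Cn.
\end{equation}
\end{lema}

\begin{proof}
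Let $Z_\Sigma=Z\mu(\Sigma)$, and let $Z_z$ be the partition function of the retained points in the active cube $z$. Then
\[
\log Z_\Sigma=\sum_z\log Z_z-\beta H(\sigma_0),
\]
and the sum has $(1-\lambda)n/m$ terms. Condition on the cube that contains each point. After rescaling, the active cubes are independent copies of the model with $m$ points of each colour, at inverse temperature $\beta(L^d/m)^{p/d}=\beta+O(\delta)$. Lemmas \ref{energy} and \ref{spare} give the second bound in \eqref{near}. They also give
\[
f_n(\beta)\ge\frac1n\E\log Z_\Sigma=f_m(\beta)+O(\delta^{1-p/d}).
\]
Letting $n\to\infty$, then $m\to\infty$ and then $\delta\to0$ shows that $\liminf f_n\ge\limsup f_m$. So $f_n$ converges. The convergence is uniform on $I$, because the $f_n$ are uniformly Lipschitz. The first bound in \eqref{near} now follows from the last display.

Finally, the law of large numbers for the $\log Z_z$ gives
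\[
\limsup_n\E\big|n^{-1}\log Z_\Sigma-f_m(\beta)\big|\le C\delta^{1-p/d}.
\]
Together with \eqref{near}, this proves convergence in $L^1$.
\end{proof}

\section{Replica symmetry}\label{s-rs}

We prove one statement that serves for both theorems. Let $n=n_k\to\infty$ and $\beta=\beta_k\in I$. A sequence of pairs $(\nu^1,\nu^2)$ is \emph{admissible} in either of two cases:
\begin{itemize}
\item $\nu^1=\nu^2=\mu$;
\item $p<d$, one of the measures is $\mu$ and the other is $\mu^{\delta_k,m_k}$. Here $\delta_k\to0$, $m_k\to\infty$, and $m_k$ and $n_k$ are large enough for Lemmas \ref{spare} and \ref{free}.
\end{itemize}

\begin{prop}\label{main}
Along an admissible sequence, $\E\,\cD(\nu^1,\nu^2)\to0$.
\end{prop}

Let $g$ attain the maximum in $\cD(\nu^1,\nu^2)$. Given the points, sample $(\sigma,\tau)$ from $\nu^1\otimes\nu^2$, and let $o$ be an independent uniform point of $\Lambda$. From now on $\P$ includes this randomness. Define
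\[
g_r(\sigma)=\sum_{i:\,y_i\in B(o,r)}g(i,\sigma(i)),\qquad X_r=g_r(\sigma)-g_r(\tau).
\]
Write $|B_r|$ for the volume of a ball of radius $r$. For nonnegative variables $\varphi_i$ independent of $o$,
\begin{equation}\label{avg}
\E\sum_{i:\,y_i\in B(o,r)}\varphi_i\le\frac{|B_r|}n\,\E\sum_i\varphi_i.
\end{equation}
Let $L_s(i)$ be the total length of the edges traversed in $s$ steps from $i$, in both directions. Since $\E\nu^a(H)\le Cn$ for $a=1,2$,
\begin{equation}\label{length}
\E\sum_iL_s(i)\le Csn.
\end{equation}

A ball is \emph{regular} if it lies in $\Lambda$ and, when a glued measure is present, it lies in one active cube and contains no spare point. By Lemma \ref{spare}, for each fixed $R$ the ball $B(o,R)$ is regular with probability tending to one.

We use two ways of expressing that several strands are present. Let $U(R,s)$ be the set of reds $i$ such that $B(y_i,R)$ contains two $s$-separated reds. For $R<R'$, let $\cA(R,R')$ be the event that $F$ contains three edge-disjoint paths, each from a red in $B(o,R)$ to a vertex outside $B(o,R')$.

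It is enough to prove the proposition along a subsequence of any given subsequence. So we may assume that the limits
\[
u(R,s)=\lim_k\E|U(R,s)|/n,\qquad\lim_k\P(\cA(R,R'))
\]
exist for all integers $R,R',s$. Both are nondecreasing in $R$ and nonincreasing in the second argument. The radii below are integers.

\begin{lema}\label{nodrift}
For every $R$ and every $\eta>0$,
\[
\lim_{r\to\infty}\,\limsup_{R'\to\infty}\,\limsup_{k\to\infty}\,\P\big(\cA(R,R'),\ |X_r|>\eta r^d\big)=0.
\]
\end{lema}

\begin{proof}
Fix $\eps\in(0,1)$. Put $u(R)=\inf_su(R,s)$, and choose $R_1$ with $u(R_1)\ge\sup_Ru(R)-\eps$.

Call a red $i$ \emph{exceptional} if $B(y_i,2R_1)$ contains more than $K$ reds, or if a red in $B(y_i,R_1)$ has an edge longer than $K$. The expected number of reds with such a long edge is at most $CnK^{-p}$, and the numbers of reds in balls of fixed radius have bounded moments. By Cauchy--Schwarz, we can choose $K$ so that the expected number of exceptional reds is at most $\eps n$.

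Let $s$ be given by Lemma \ref{switch} for $(\eps,R_1,K)$. Call a red \emph{long} if its cycle has size greater than $s$. A long red in $U(R_1,2s)$ that is not exceptional is $(R_1,K,s)$-good, since one of two $2s$-separated reds is more than $s$ steps from it.

Put $h(i)=g(i,\sigma(i))-g(i,\tau(i))$, so that $X_r$ is the sum of $h(i)$ over the reds in $B(o,r)$. We split this sum into two parts.

\emph{Cycles of size at most $s$.} By \eqref{avg} and \eqref{length}, the expected number of reds in $B(o,r)$ whose cycle has size at most $s$ and leaves $B(o,2r)$ is at most $Csr^{d-1}$. If $B(o,2r)$ is regular, then exchanging $\sigma$ and $\tau$ on a cycle inside it preserves $\nu^1\otimes\nu^2$. Given $F$, the contributions of such cycles therefore have independent symmetric signs. The total contribution of those of size at most $s$ has second moment at most $Csr^d$.

\emph{Long reds.} An event of $\mu\otimes\mu$-probability at most $e^{-cn}$ has $\nu^1\otimes\nu^2$-probability tending to zero in mean, by \eqref{near}. So Lemma \ref{switch} provides a random $T\le s$, independent of $o$, with
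\begin{equation}\label{goodsum}
\E\sum_{i\text{ good}}\alpha_T(i)\le(3\eps+o(1))n.
\end{equation}
For each long red, replace $h(i)$ by $T^{-1}\sum_{t=1}^Th(\kappa^ti)$. This is the drift of an arm at $i$, so its modulus is at most $\alpha_T(i)$. The replacement changes the sum only through pairs $i,\kappa^ti$ with exactly one member in $B(o,r)$. Two balls of radius $r$ with centres at distance $D$ have a symmetric difference of volume at most $Cr^{d-1}D$. By \eqref{length}, the expected change is at most $Csr^{d-1}$. By \eqref{avg} and \eqref{goodsum}, the good reds in $B(o,r)$ then contribute at most $(3\eps+o(1))|B_r|$ in expectation.

It remains to count the long reds that are not good. Given $r\ge R_1$, choose $s'\ge2s$ with $u(R+r,s')\le u(R+r)+\eps$. Then
\begin{equation}\label{stab}
u(R+r,s')-u(R_1,s')\le2\eps.
\end{equation}
By \eqref{avg} and \eqref{length}, with probability at least $1-C|B_R|s'/(R'-R)$ every red in $B(o,R)$ has $L_{2s'+1}(i)<R'-R$. Suppose that this holds and that $\cA(R,R')$ occurs. Then each of the three paths makes more than $2s'+1$ steps.

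We claim that two of the three starting reds are $s'$-separated. If not, all three lie in the segment of reds within $s'$ steps of the first one. Each path must leave this segment, and only two edges do so. This contradicts edge-disjointness.

It follows that every red in $B(o,r)$ belongs to $U(R+r,s')$. If such a red is long and not good, then it is exceptional or it lies in $U(R+r,s')\setminus U(R_1,s')$. By \eqref{avg} and \eqref{stab}, the expected number of reds of these two kinds in $B(o,r)$ is at most $(3\eps+o(1))|B_r|$.

Markov's inequality now bounds the iterated upper limit in the statement by $C\eps/\eta$, and $\eps$ is arbitrary.
\end{proof}

\paragraph{Carrying points between two balls.}
Fix $r_0\ge1$, and let $\rho\ge4r_0$ be even. Let $v=o+\rho\xi$, where $\xi$ is independent and uniform on $\{1\le|\xi|\le2\}$. The balls $B=B(o,r_0)$ and $B'=B(v,r_0)$ are disjoint and lie in $B(o,3\rho)$. Let $\cH$ be the event that $B(o,3\rho)$ is regular and that each of $B,B'$ contains at least four reds. Then $\limsup_k\P(\cH^c)\to0$ as $r_0\to\infty$, uniformly in $\rho$.

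On $\cH$ we define configurations $Y^j$ for $|j|\le4$. Let $Y^0$ be the original one. For $j>0$, obtain $Y^j$ from $Y^{j-1}$ by choosing a red uniformly in $B$ and moving it to a uniform point of $B'$. Define $Y^{-1},\dots,Y^{-4}$ in the same way, moving reds from $B'$ to $B$. These moves do not change the spare points or the set $\Sigma$. Write $\nu^a_j$ for the measure $\nu^a$ built on $Y^j$, and $e^{\Phi^a_j}$ for its normalising constant, which is $Z$ or $Z_\Sigma$.

Let $E$ be an event determined by the points, $o$, $v$ and a pair of matchings. Sampling that pair from $\nu^1_j\otimes\nu^2_j$, we have
\begin{equation}\label{contig}
\P(\cH,\ E\text{ occurs for }Y^j)\le C(r_0)\,\P(E)^{1/2}.
\end{equation}
To see this, condition on $o$, $v$ and the blue points and, in the glued case, on the cube containing each red. The reds are then independent and uniform in their cubes, or in $\Lambda$. Since $|B|=|B'|$, one move multiplies their joint density by at most the number $N$ of reds in $B\cup B'$. The moves do not change $N$, and $\E N^8\le C(r_0)$. Cauchy--Schwarz gives \eqref{contig}.

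We write $O_\P(1)$ for a variable $W$ with the following property: for every $\eta>0$ there is $M=M(\eta,r_0)$ such that $\limsup_k\P(\cH,|W|>M)\le\eta$ for all $\rho$. The uniformity in $\rho$ is essential. For $a=1,2$ and in each configuration $Y^j$,
\begin{equation}\label{tight}
\max_{y_i\in B\cup B'}\nu^a_j(D_i^p)=O_\P(1),\qquad
\max_{y_i\in B,\ y_{i'}\in B'}|G_{ii'}|=O_\P(1).
\end{equation}
For a glued measure, $G_{ii'}$ is computed from the retained points of the cube containing $o$.

By \eqref{contig}, it is enough to check \eqref{tight} for $j=0$. The first bound follows from \eqref{avg}, which also holds with $v$ in place of $o$. For the second, given the points, the probability that $y_i\in B$ and $y_{i'}\in B'$ is at most
\[
C(r_0)\,n^{-1}\rho^{-d}\,\one\{|y_i-y_{i'}|\le3\rho\}.
\]
So Lemmas \ref{doubling} and \ref{ward} apply. In the glued case, condition on the active cube containing $o$, rescale it, and use the same lemmas with $m$ in place of $n$.

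\begin{lema}\label{linear}
Let $\psi^a=\Phi_1^a-\Phi_0^a$. Then $\Phi^a_j=\Phi^a_0+j\psi^a+O_\P(1)$ for $|j|\le4$.
\end{lema}

\begin{proof}
Drop the superscript and fix $|j|\le3$. In $Y^j$ there is a red $i$, at some $b\in B$, whose move to some $c'\in B'$ gives $Y^{j+1}$. There is also a red $i'$, at some $c\in B'$, whose move to some $b'\in B$ gives $Y^{j-1}$. As a function of the positions of these two reds, the normalising constant satisfies
\[
e^{\Phi_j}=Z(b,c),\qquad e^{\Phi_{j+1}}=Z(c',c),\qquad e^{\Phi_{j-1}}=Z(b,b').
\]
Apply \eqref{jensen} and \eqref{tight} in $Y^{j-1}$. They show that $\log Z(b,b)$ and $\log Z(b',b')$ are both at least $\log Z(b,b')-O_\P(1)$. On the other hand, $Z(b,b)Z(b',b')\le2Z(b,b')^2$ by Lemma \ref{doubling}. Hence $\log Z(b,b)=\Phi_{j-1}+O_\P(1)$. In the same way $\log Z(c,c)=\Phi_{j+1}+O_\P(1)$. Therefore
\[
\Phi_{j+1}+\Phi_{j-1}-2\Phi_j=-G_{ii'}+O_\P(1)=O_\P(1),
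\]
by \eqref{tight} in $Y^j$. Sum these second differences.
\end{proof}

Let $\zeta=1$ if $\psi^2\ge\psi^1$, and $\zeta=-1$ otherwise. By Lemma \ref{linear},
\begin{equation}\label{ratio}
\Phi^1_{2\zeta}+\Phi^2_{2\zeta}-\Phi^1_0-\Phi^2_{4\zeta}=-2|\psi^2-\psi^1|+O_\P(1)\le O_\P(1).
\end{equation}
Define a law $\widetilde\P$ that differs from $\P$ only in that, on $\cH$, the pair $(\sigma,\tau)$ is sampled from $\nu^1_0\otimes\nu^2_{4\zeta}$. Under $\widetilde\P$ we still compute $g$, $X_r$ and $\cA(R,R')$ from the positions in $Y^0$.

\begin{lema}\label{arms}
For every $r_0$,
\[
\lim_{\rho\to\infty}\,\limsup_{R'\to\infty}\,\limsup_{k\to\infty}\,\widetilde\P\big(\cH\setminus\cA(3\rho,R')\big)=0.
\]
\end{lema}

\begin{proof}
Call the four moved reds \emph{marks}. Colour $\sigma$ black and $\tau$ white. Measure the black edges in $Y^0$ and the white edges in $Y^{4\zeta}$.

Fix $\eta>0$. By \eqref{tight} and \eqref{ratio}, there is $M$, independent of $\rho$, such that the following holds on $\cH$ outside an event of $\widetilde\P$-probability $\eta+o(1)$. The eight edges at the marks have length at most $M$, the left side of \eqref{ratio} is at most $M$, and $B(o,R')$ is regular. Assume this, and assume that $\cA(3\rho,R')$ fails.

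Leave a mark along its black edge and follow $F$ until the first arrival at a mark, which happens along a white edge. This gives four edge-disjoint \emph{arcs}. An arc that leaves $B(o,R')$ splits into two paths from marks to the outside of that ball. So at most one arc leaves it.

Choose two arcs inside $B(o,R')$ by a fixed rule, and exchange the colours along them. Of the four edges at the marks that were black, two are now black and two are white. The same is true of the four that were white. In $Y^{2\zeta}$, two marks are still in their original ball and two have been moved. Attach the formerly black edges to the first two marks, and the formerly white edges to the other two, giving each mark one edge of each colour.

The result is a pair of matchings $(\sigma',\tau')$ of $Y^{2\zeta}$. It has the following properties.
\begin{enumerate}
\item It lies in the support of $\nu^1_{2\zeta}\otimes\nu^2_{2\zeta}$, because all changes took place in a regular ball.
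\item Its weight is at least $e^{-8\beta(M+2r_0)^p}$ times that of $(\sigma,\tau)$. Indeed, only eight edges have changed length, and the red end of each has stayed in the same ball, $B$ or $B'$.
\item It has at most $(4!)^2$ preimages. The exchanged arcs are those starting with a white edge at an unmoved mark, so only the assignment of edges to marks has been lost.
\item It belongs to $\cA(r_0,\rho/2)$, because every arc now joins a mark in $B$ to a mark in $B'$.
\item It does not belong to $\cA(3\rho,R')$. The paths in that event can be started at their last red in $B(o,3\rho)$. So the event depends neither on the positions of the marks in that ball, nor on which mark each of the eight edges is attached to.
\end{enumerate}
By properties 1--3 and \eqref{ratio}, the $\nu^1_0\otimes\nu^2_{4\zeta}$-probability of the pairs considered is at most $C(M,r_0)$ times the $\nu^1_{2\zeta}\otimes\nu^2_{2\zeta}$-probability of their images. Properties 4 and 5, and \eqref{contig} for $j=\pm2$, give
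\[
\widetilde\P\big(\cH\setminus\cA(3\rho,R')\big)
\le\eta+o(1)+C(M,r_0)\,\P\big(\cA(r_0,\rho/2)\setminus\cA(3\rho,R')\big)^{1/2}.
\]
The last probability is at most $\P(\cA(r_0,\rho/2))-\P(\cA(r_0,R'))$. The function $t\mapsto\lim_k\P(\cA(r_0,t))$ is monotone and bounded. So this difference vanishes when $k$, $R'$ and $\rho$ tend to infinity in that order.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
For fixed $r_0$ and $\rho$, the density of $\widetilde\P$ with respect to $\P$ is tight under $\widetilde\P$ as $k\to\infty$. Indeed, on $\cH$ it is at most
\[
\exp\Big\{\Phi^2_0-\Phi^2_{4\zeta}+\beta\sum_{i\text{ mark}}|y_i-x_{\tau(i)}|^p\Big\},
\]
with $y_i$ taken in $Y^0$. The difference $\Phi^2_0-\Phi^2_{4\zeta}$ is bounded above in probability by \eqref{jensen} and \eqref{tight}, applied to four successive moves of length at most $3\rho$. The sum is tight by \eqref{tight} in $Y^{4\zeta}$. Consequently Lemma \ref{nodrift} also holds under $\widetilde\P$.

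Given $\eta>0$, choose $r_0$ so that $\cH^c$ has small probability, and then choose $\rho$ by Lemma \ref{arms}. We obtain
\begin{equation}\label{forced}
\limsup_{r\to\infty}\,\limsup_{k\to\infty}\,\widetilde\P\big(|g_r(\sigma)-g_r(\tau)|>\eta r^d\big)\le\eta.
\end{equation}
Call a family $W_{k,r}$ \emph{negligible} if $\lim_r\limsup_k\P(|W_{k,r}|>\eta r^d)=0$ for every $\eta>0$.

Under $\widetilde\P$, given the configurations, $\sigma$ has law $\nu^1$ and is independent of $\tau$. Let $\sigma'$ be a second independent sample of $\nu^1$, and apply \eqref{forced} to both $\sigma$ and $\sigma'$. The joint law of the original points, $o$, $\sigma$ and $\sigma'$ does not involve $r_0$ or $\rho$, and $\eta$ is arbitrary. So $g_r(\sigma)-g_r(\sigma')$ is negligible. The roles of $\nu^1$ and $\nu^2$ can be exchanged, so the same holds for two independent samples of $\nu^2$.

By the tightness of the density, the difference remains negligible if one of these two samples of $\nu^2$ is replaced by the matching $\tau$ of $\widetilde\P$. Combining this with \eqref{forced}, we find that $X_r$ is negligible under $\P$. Since $X_r/r^d$ is bounded in $L^2$,
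\[
\lim_{r\to\infty}\limsup_{k\to\infty}\E|X_r|/|B_r|=0.
\]
Finally, the average of $X_r/|B_r|$ over $o$ equals $(g(\sigma)-g(\tau))/n$, up to the contribution of the reds within distance $r$ of $\partial\Lambda$. Hence $\E\,\cD(\nu^1,\nu^2)\le\E|X_r|/|B_r|+o(1)$ for each $r$, and the proposition follows.
\end{proof}

For a fixed matching $\tau$, the function $nQ(\cdot,\tau)$ has the form $g(\cdot)$. Replacing one matching at a time, we see that if $\sigma,\sigma'\sim\nu$ and $\tau,\tau'\sim\nu'$ are independent, then
\begin{equation}\label{overlap}
\text{the mean of }|Q(\sigma,\sigma')-Q(\tau,\tau')|\text{ is at most }2\cD(\nu,\nu').
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
Apply Proposition \ref{main} with $\nu^1=\nu^2=\mu$ and an arbitrary sequence $\beta_k\in I$. Since $0\le Q\le1$, \eqref{overlap} gives $\operatorname{Var}_{\mu\otimes\mu}(Q)\le\cD(\mu,\mu)$.
\end{proof}

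\section{The limit of the overlap}\label{s-limit}

\begin{proof}[Proof of Theorem \ref{T2}]
The convergence of the free energy is part of Lemma \ref{free}. Let $\eps(\delta)$ be the iterated upper limit in \eqref{local}, before $\delta$ is sent to zero. If $\eps(\delta)$ did not tend to zero, we could choose $\delta_k$, then $m_k$, then $n_k$ and $\beta_k$, to form an admissible sequence contradicting Proposition \ref{main}. This proves \eqref{local}.

Let $q_n(\beta)=\E[\mu\otimes\mu(Q)]$. For fixed $n$ this is continuous in $\beta$. Put $\beta_\delta=\beta(1+\delta)^{p/d}$. Two samples of $\mu^{\delta,m}$ agree on the spare points, so their overlap is
\[
\lambda+\frac mn\sum_{z\text{ active}}Q_z,
\]
where $Q_z$ is the overlap in the cube $z$. Given the cube containing each point, the $Q_z$ are independent. Their common mean is $q_m(\beta(L^d/m)^{p/d})$, which tends to $q_m(\beta_\delta)$ as $n\to\infty$. The law of large numbers, Lemma \ref{spare} and \eqref{overlap} give
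\begin{equation}\label{cauchy}
\limsup_{m\to\infty}\,\limsup_{n\to\infty}\,\E\big[\mu\otimes\mu\big(|Q-q_m(\beta_\delta)|\big)\big]\le2\eps(\delta)+2\delta,\qquad\beta\in I.
\end{equation}
The right side is arbitrarily small. Hence $q_n(\beta)$ converges to a limit $q(\beta)$, and $Q\to q(\beta)$ in $L^1$. As $I$ is arbitrary, this holds for every $\beta>0$.

Using the convergence at $\beta_\delta$ in \eqref{cauchy}, we get $|q(\beta)-q(\beta_\delta)|\le2\eps(\delta)+2\delta$ for all $\beta\in I$ and all $\delta\in(0,1)$. Thus $q$ is uniformly continuous on $I$.
\end{proof}

\appendix
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix}

We prove Lemma \ref{spare}. Take $n$ so large that $(1+\delta/2)m\le L^d\le(1+\delta)m$. Let $N_z$ be the number of reds in the cube $C_z$ of the partition. It is binomial with mean $L^d$, so a cube is inactive with probability at most $2e^{-c\delta^2m}$. The number of spare reds in $C_z$ is
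\[
\xi_z=N_z-m\one\{C_z\text{ is active}\}.
\]
It follows that $\lambda\ge1-m/L^d\ge\delta/3$, and that $\E\lambda\le2\delta$ for large $m$.

Let $\varphi=\sum_z\xi_zL^{-d}\one_{C_z}$. We transport the spare reds to the density $\varphi$, and then $\varphi$ to the constant density $\lambda$. The spare blues are transported to $\lambda$ in the same way. The cost $H(\sigma_0)$ is $W_p^p$ between the two sets of spare points. By the triangle inequality, it is enough to bound the two costs for the reds.

Given the cube containing each point, the spare reds are independent and uniform in their cubes. By \eqref{akt} and the concavity of $t\mapsto t^{1-p/d}$, the first transport has expected cost at most
\begin{equation}\label{a1}
CL^p\sum_z\E\,\xi_z^{1-p/d}\le Cn\delta^{1-p/d}.
\end{equation}

For the second, solve $-\Delta u=\varphi-\lambda$ in $\Lambda$ with Neumann boundary conditions. The Benamou--Brenier formula gives
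\begin{equation}\label{a2}
W_p^p(\varphi,\lambda)\le C\lambda^{1-p}\int_\Lambda|\nabla u|^p;
\end{equation}
see the proof of \cite[Lemma 3.4]{GT}. Let $u_z$ be the Neumann solution of $-\Delta u_z=L^{-d}\one_{C_z}-1/n$. Then $\sum_z\nabla u_z=0$, and $\E\xi_z$ does not depend on $z$. Hence
\[
\nabla u=\sum_z(\xi_z-\E\xi_z)\nabla u_z.
\]
Reflecting to the torus $\mathbb T$ gives $|\nabla u_z(x)|\le C(L+\operatorname{dist}(x,C_z))^{1-d}$. Therefore $\sum_z|\nabla u_z(x)|^2\le CL^{2-2d}$.

Multinomial counts are negatively associated. So are the union of two independent negatively associated families, and increasing functions of disjoint subfamilies \cite{JP}. Thus each of the families $(N_z)$ and $(m\one\{C_z\text{ is active}\})$ is negatively associated. Let $r=\max\{p,2\}$. For large $m$, the members of both families have centred $L^r$ norm at most $CL^{d/2}$.

Rosenthal's inequality
\[
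\E\Big|\sum_zX_z\Big|^r\le C\sum_z\E|X_z|^r+C\Big(\sum_z\E X_z^2\Big)^{r/2}
\]
holds for centred negatively associated variables \cite{Shao}. Apply it to each family, separately for the positive and negative parts of each coordinate of $\nabla u_z(x)$. This gives $\E|\nabla u(x)|^p\le CL^{p(1-d/2)}$. By \eqref{a2}, the second transport has expected cost at most $Cn\delta^{1-p}L^{p(1-d/2)}$. Since $d\ge3$, this is at most $n\delta$ for large $m$. Together with \eqref{a1}, this proves the lemma.\qed

\end{document}
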